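\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\dk}{\partial_\kappa}

\begin{document}

\title{Breaking of nearly linear dispersive waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Resonances among many small waves are used to show that quasilinear Klein--Gordon equations with periodic boundary conditions have arbitrarily small smooth solutions which break in finite time. This holds for every value of the mass, and the solutions stay nearly linear in amplitude until they break. The result is applied to the rotating shallow water equations and to the Euler--Poisson system for electrons. For both, small data global regularity, which is known on the line, fails on every circle.
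\end{abstract}

\section{Introduction}

Linear waves on a circle do not decay, so dispersion can weaken a nonlinearity only by making it oscillate. For KdV this averaging was made explicit by Babin, Ilyin and Titi \cite{bit}. Erdo\u{g}an, Tzirakis and Zharnitsky \cite{etz} used it to prove that high frequency solutions follow the linear flow for a long time. They describe it as the feature that distinguishes a dispersive equation from the Burgers equation, in analogy with the regularizing effect of fast rotation \cite{bmn}. KdV, however, is integrable, and a basic question remains. If dispersion is added to a system that forms shocks, does averaging keep small smooth periodic waves smooth forever, or does it only postpone their breaking?

This article answers the question for the quasilinear Klein--Gordon equation
\begin{equation}\label{kg}
u_{tt}-P(u_x)_x+\mu u=0,\qquad x\in\T=\mathbb R/2\pi\Z .
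\end{equation}
Breaking is only postponed, whatever the value of the mass $\mu$. The mean of $u$ decouples, and we always take it to be zero.

\begin{theo}\label{main}
Let $\mu>0$. Let $P$ be smooth near $0$, with $P(0)=0$, $P'(0)=1$ and
\begin{equation}\label{hyp}
P''(0)\neq0,\qquad (1/P')''(0)\neq0 .
\end{equation}
For every $s\geq3$ there is $R=R(s)$ with the following property. For each sufficiently small $\eps>0$ there are real trigonometric polynomials $u_0,u_1$ with
\[
\|u_0\|_{H^{s+1}}+\|u_1\|_{H^s}\leq\eps
\]
such that the smooth solution of \eqref{kg} with data $(u_0,u_1)$ has a finite lifespan $T\leq\eps^{-R}$, and
\[
\sup_{0\le t<T}\|(u_x,u_t)\|_{\infty}\leq\eps,\qquad \limsup_{t\to T}\|(u_{xx},u_{xt})\|_{\infty}=\infty .
\]
Moreover, for some $b>0$ and finitely many $k_j,\Omega_j$,
\begin{equation}\label{nearlin}
\sup_{0\le t<T}\Big\|u_x-b\sum_j\cos(k_jx-\Omega_jt)\Big\|_\infty\leq\eps b .
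\end{equation}
The lifespan is also finite for all data near $(u_0,u_1)$ in $H^{s+1}\times H^s$.
\end{theo}

A wave $u_x=b\cos nx$ steepens at the rate $bn$ and disperses at the rate $\mu/n$. Thus, for the data in the theorem, dispersion dominates at every frequency, and the classical argument of Lax \cite{lax} does not apply to them. By \eqref{nearlin}, the solution looks like a sum of linear waves, with shifted frequencies, up to the instant at which it breaks.

On the line, small localized solutions are global for the physical models covered by \eqref{kg}; see Guo, Han and Zhang \cite{ghz} and Cheng, Qu and Xie \cite{cqx}. On the circle, normal forms give almost global existence. For classes of Hamiltonian quasilinear Klein--Gordon equations and almost every mass, Delort \cite{del1,del2} proved that the lifespan is at least of order $\eps^{-M}$ once $s$ is large in terms of $M$. Theorem~\ref{main} shows that, for \eqref{kg}, no value of the mass can give more: at each fixed regularity the shortest lifespan is bounded by a power of $1/\eps$.

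Earlier instability results on tori concern the growth of Sobolev norms of solutions that remain smooth. For NLS, arbitrarily large growth was found by Colliander, Keel, Staffilani, Takaoka and Tao \cite{ckstt}, and unbounded growth recently by Chen \cite{chen}. The closest works to ours are those of Maspero and Murgante \cite{mm}, on a fractional quasilinear NLS, and of Langella, Maspero, Murgante and Terracina \cite{lmmt}, on water waves with a resonant value of the vorticity. There, two resonant waves create a transport term with a hyperbolic zero, which drives energy to high frequencies. We borrow this idea. Whether such a cascade can end in a singularity is raised in \cite{lmmt} as an open problem for water waves. We know of no earlier construction of singularities from data that are small in high Sobolev norms for a quasilinear Klein--Gordon equation on the circle.

In our setting two waves are not enough, and for a typical mass no exact resonance is available. The proof has three parts.

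\medskip\noindent
a) We use $r$ short waves, where $r$ is large in terms of $s$. Exponential sum estimates provide wave numbers that are so close to resonance with the characteristics that a tiny nonlinear frequency shift closes the gap.

\medskip\noindent
b) The resonant waves focus the characteristics at an exponential rate. Showing that this rate is not zero is delicate, because it vanishes to leading order. Indeed, short waves obey the integrable reduced Ostrovsky equation \cite{ghj}. An exact identity isolates the first correction, and a recursion in $r$ shows that it does not vanish.

\medskip\noindent
c) A much smaller and shorter wave is placed on a focusing characteristic. Its slope grows until a Riccati equation makes it blow up. Meanwhile the whole perturbation is controlled in $H^{-1/2}$, a norm that the focusing does not change.

\medskip
Our second motivation comes from shallow water waves. With rotation included, the shallow water equations reduce exactly to \eqref{kg}. In Section~\ref{phys} we deduce that no rate of rotation protects small periodic waves from breaking, and we treat the Euler--Poisson system in the same way. We make no claim about the full water wave equations or about generic data.

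\section{Normal form reduction along the characteristics}\label{nf}

In this section we construct approximate solutions with many phases and isolate the resonant part of their characteristic flow. Replacing $u$ by $-u$ if necessary, we assume $P''(0)>0$. Put
\[
w=u_x,\qquad c=\sqrt{P'(w)},\qquad c_1=c'(0)>0,\qquad D_\pm=\partial_t\pm c\,\partial_x .
\]
Then $w_{tt}-P(w)_{xx}+\mu w=0$. The slopes $y_\pm=\sqrt c\,D_\mp w$ satisfy Riccati equations, as in \cite{lax}:
\begin{equation}\label{ric}
D_\pm y_\pm=Ay_\pm^2-q,\qquad A(w)=\frac{c'}{2c^{3/2}},\quad q(w)=\mu\sqrt c\,w .
\end{equation}
For an arbitrary smooth $w$ we have $\pm c_x=D_\pm\log\sqrt c-Ay_\pm$. Hence, for any function $\phi$ with $\phi_x\ne0$,
\begin{equation}\label{kin}
Ay_\pm=D_\pm\log|\sqrt c\,\phi_x|-\frac{(D_\pm\phi)_x}{\phi_x}.
\end{equation}

Let $L=\sqrt c\,\partial_x$. Since $[D_+,L]=Ay_+L$, differentiating \eqref{ric} gives
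\[
D_+Ly_+=3Ay_+Ly_++(A'y_+^2-q')\Big(\frac{D_+w}{2\sqrt c}-\frac{y_+}{2c}\Big).
\]
We remove the terms containing $D_+w$ by differentiation by parts. Define $b_1(w)$ and $b_2(w)$ by
\[
b_1'=\frac{A'}{2\sqrt c},\quad b_1(0)=\frac{A'(0)}{2A(0)},\qquad b_2'=\frac{q'}{2\sqrt c},\quad b_2(0)=\frac{\mu}{6A(0)} .
\]
Then $F=Ly_+-b_1y_+^2+b_2$ satisfies
\begin{equation}\label{Fid}
D_+F=3Ay_+F+g_3y_+^3+g_1y_+,
\end{equation}
where $g_3=Ab_1-A'/(2c)$ and $g_1=q'/(2c)+2b_1q-3Ab_2$. Our choice of constants gives $g_1(0)=g_3(0)=0$, and by \eqref{hyp}
\[
g_1'(0)=\mu\Big(\frac{A'(0)}{2A(0)}-\frac32A(0)\Big)=-\frac{\mu}{4c_1}\,(1/P')''(0)\neq0 .
\]

\subsection*{Multiphase waves}
Fix integers $M>r\geq4$. Let $N$ be large and $h=1/N$. We use wave numbers $k=N\kappa\in\Z^r$ of both signs. Put
\[
\nu(k_j)=k_j\Big(\sqrt{1+\mu/k_j^2}-1\Big),\qquad \omega_j=k_j+\nu(k_j),\qquad \tau_j=1/\kappa_j .
\]
Thus $\omega_j$ is the frequency of a linear wave moving to the right. We look for
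\[
w=\frac{\mu h^2}{2c_1}\,Q(\theta),\qquad \theta=kx-\Omega t\in\T^r,\qquad \Omega=k+\frac{\mu h}2\,\xi .
\]
With $\dk=\kappa\cdot\partial_\theta$ and $\partial_\xi=\xi\cdot\partial_\theta$, the equation for $w$ becomes
\begin{equation}\label{Qeq}
\Big(1+\partial_\xi\dk+\frac{\mu h^2}4\partial_\xi^2\Big)Q=\frac12\dk^2\big(Q^2\,G_0(h^2Q)\big),
\end{equation}
where $G_0$ is smooth and $G_0(0)=1$. Also
\[
D_+=\frac{\mu h}2\,\cD,\qquad \cD=-\partial_\xi+\tilde Q\,\dk,\qquad \tilde Q=\frac{2(c-1)}{\mu h^2}=Q+O(h^2Q^2).
\]
At $h=0$, \eqref{Qeq} is the reduced Ostrovsky equation $\dk\cD Q=Q$.

Write $\one=(1,\dots,1)$ and $|\ell|=\sum|\ell_j|$. For almost every $\tau$ in the hyperplane $\one\cdot\tau=0$, and all $\ell\in\Z^r$ with $0<|\ell|\leq M$,
\begin{equation}\label{gen}
\begin{gathered}
\ell\cdot\kappa\neq0,\qquad \ell\cdot\tau\neq0\ \text{ unless }\ell\in\Z\one,\\
(\ell\cdot\kappa)(\ell\cdot\tau)\neq1\ \text{ unless }\ell=\pm e_j .
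\end{gathered}
\end{equation}
Indeed, $\ell\cdot\kappa$ has a pole along $\tau_j=0$ whenever $\ell_j\neq0$. So the last expression can be identically $1$ only if exactly one $\ell_j$ is nonzero, and then $\ell_j^2=1$. We fix such a point $\kappa^0$ and let $\kappa$ vary in a small box $\cK$ centered at it.

We solve \eqref{Qeq} by a Lindstedt series in an amplitude $a$. We require $Q$ to be real and even, with Fourier coefficients $Q_{\pm e_j}=a\alpha_j$. The vector $\alpha$ is close to $\one$, and equals $\one$ unless stated otherwise. At order $a^d$ only harmonics $|\ell|\leq d$ occur. The harmonics $\pm e_j$ determine
\[
\xi_j=\frac{2N}{\mu}\nu(k_j)+O(a^2).
\]
The others are found by dividing by $1-(\ell\cdot\kappa)(\ell\cdot\tau)+O(h^2)$, and $Q_0=0$. We stop at order $a^M$, so that \eqref{Qeq} holds up to $O(a^{M+1})$.

All functions of $\theta$ constructed in this section are smooth in $(h,\kappa,a,\theta)$, including at $h=0$. Their Taylor coefficients of order $a^d$ contain only harmonics $|\ell|\leq d$. The error terms are uniform, together with their $\theta$ derivatives.

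Next we straighten $\cD$. By \eqref{gen}, every harmonic with $0<|\ell|\leq r$ except $\pm\one$ can be removed, order by order. This gives an odd function $\beta=O(a)$ and constants $V,\gamma$ such that
\[
\tilde Q+\cD\beta=V+a^r\gamma\cos(\one\cdot\theta)+O(a^{r+1}).
\]
In the new angles $\vartheta=\theta+\kappa\beta$, and with $\phi=\one\cdot\vartheta$,
\begin{equation}\label{straight}
\cD\vartheta=-(\xi-V\kappa)+a^r\gamma\kappa\cos\phi+O(a^{r+1}).
\end{equation}
Two quantities govern this flow: the detuning $\one\cdot(\xi-V\kappa)$ and the coefficient $\gamma$.

\subsection*{The detuning}
We have
\begin{equation}\label{det}
\one\cdot(\xi-V\kappa)=\frac{2N}\mu\sum_j\nu(k_j)-a^2\Theta(h,\kappa)+O(a^3).
\end{equation}
At $h=0$, to leading order in $a$, equation \eqref{Qeq} gives
\[
Q_{2e_i}=\frac23a^2\kappa_i^2,\qquad Q_{e_i\pm e_j}=\pm a^2\frac{\kappa_i\kappa_j(\kappa_i\pm\kappa_j)^2}{\kappa_i^2\pm\kappa_i\kappa_j+\kappa_j^2},
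\]
and $\xi_i-\tau_i=\kappa_i\big(Q_{2e_i}+\sum_{j\neq i,\pm}Q_{e_i\pm e_j}\big)$. To the same accuracy, $\beta=2a\sum\kappa_j\sin\theta_j$ and $V=2a^2\sum\kappa_j^2$. Therefore
\[
\Theta(0,\kappa)=\frac43\sum_i\kappa_i^3+2\sum_{i\neq j}\frac{\kappa_i\kappa_j^6}{\kappa_i^4+\kappa_i^2\kappa_j^2+\kappa_j^4}.
\]
This behaves like $\frac43\kappa_1^3$ as $\tau_1\to0$, so it does not vanish identically on the hyperplane.

\subsection*{The resonant coefficient}
We will read off $\gamma$ from \eqref{Fid}. We have
\[
y_+=-\frac{\mu h}{c_1}\big(\dk Q+O(h^2)\big),\qquad F=\frac{\mu}{3c_1}\big(1-3\dk^2Q+O(h^2)\big).
\]
Hence $(g_3y_+^3+g_1y_+)/F=h^3\cR$, where $\cR$ is smooth and
\[
\cR|_{h=0}=-\frac{3\mu g_1'(0)}{2c_1}\,\frac{Q\,\dk Q}{1-3\dk^2Q}.
\]
As a function of $\vartheta$, $\cR$ has a Fourier coefficient at the harmonic $\one$ of the form $a^r\cR_*(h,\kappa)+O(a^{r+1})$. We claim that $\cR_*(0,\kappa)\neq0$ almost everywhere on the hyperplane.

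Set $h=0$ and $W_j=ae^{i\vartheta_j}$. From each Taylor series keep only the monomials $W_S=\prod_{j\in S}W_j$, $S\subset\{1,\dots,r\}$. This operation respects products and derivatives, because the term of order $a^d$ has harmonics $|\ell|\leq d$. After it, $\cD=-\tau\cdot\partial_\vartheta$. Let $J=(1+\dk\beta)^{-1}$, so that $J\dk=\kappa\cdot\partial_\vartheta$. Modulo the monomial $W_1\cdots W_r$,
\[
\cD J=J\dk Q,\qquad \cD^2J=QJ,\qquad (1-3\dk^2Q)J^3=1 .
\]
The first identity comes from differentiating the equation for $\beta$, and the second from $\dk\cD Q=Q$. For the third, observe that $\cD$ annihilates the left side. It follows that
\[
\frac{Q\,\dk Q}{1-3\dk^2Q}=J\,\cD J\,\cD^2J=\frac12\cD\big(J(\cD J)^2\big)-\frac12(\cD J)^3 .
\]
Since $\one\cdot\tau=0$, only the last term contributes to $\cR_*$.

The same identities show that $v=\log J$ solves the Tzitz\'eica equation
\[
(\kappa\cdot\partial_\vartheta)\cD v=\tfrac13(e^v-e^{-2v});
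\]
this transformation is known, see \cite{ghj}. Rescale each $W_j$ by $-\kappa_j^2$, so that $v=\sum W_j+\cdots$. Write $\tau_S=\sum_{j\in S}\tau_j$ and $\kappa_S=\sum_{j\in S}\kappa_j$. The coefficients $v_S$ of $W_S$ are determined by
\begin{equation}\label{rec}
(\kappa_S\tau_S-1)\,v_S=\big[\tfrac13(e^v-e^{-2v})-v\big]_S,\qquad 2\leq|S|<r .
\end{equation}
Thus $\cR_*(0,\kappa)$ is a nonzero multiple of the rational function
\[
\Gamma_r(\tau)=\sum\tau_{S_1}\tau_{S_2}\tau_{S_3}J_{S_1}J_{S_2}J_{S_3},
\]
where the sum is over ordered partitions of $\{1,\dots,r\}$ into three nonempty sets.

Let $\tau$ tend, within the hyperplane, to $(\tau',0)$ with $\tau'$ generic. If $r\in S$ and $2\leq|S|\leq r-2$, the divisor in \eqref{rec} tends to infinity. By induction on $|S|$, $v_S\to0$. Since $J=e^v$, we get $J_{S\cup\{r\}}\to J_S$ for $r\notin S$, $|S|\leq r-3$. Partitions in which $\{r\}$ is a block disappear in the limit. In the others, $r$ can be added to any of the three blocks. Hence
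\[
\Gamma_r(\tau',0)=3\,\Gamma_{r-1}(\tau').
\]
Since $\Gamma_3=6\tau_1\tau_2\tau_3$, no $\Gamma_r$ vanishes identically. This proves the claim.

From now on $\kappa^0$ is chosen so that $\Theta(0,\kappa^0)\neq0$ and $\cR_*(0,\kappa^0)\neq0$ as well. We take $\cK$ so small that, for small $h$, both functions stay within a factor $3/2$ of these values.

\section{Proofs}

\noindent{\em Notation:} Let $\Lambda=\sqrt{\mu-\partial_x^2}$ and $\lambda_m=\sqrt{m^2+\mu}$. The parameters are fixed in the following order. First,
\[
p=\max(\lceil s\rceil,4C_1),
\]
where $C_1\geq6$ is an absolute constant from the proof of Proposition~\ref{stab}. Then $r=r(p)$ is given by Proposition~\ref{arith}. Next, with $A_0=A(0)/2$ and $C_*$ from Proposition~\ref{stab},
\[
B=50+2C_*/A_0,\qquad M=\lceil(r+1)(14+B(s+2))\rceil .
\]
Then we choose $\kappa^0$ and $\cK$ as in Section~\ref{nf}, and finally $N=\lceil1/\eps\rceil$. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on everything except $N$. We call the modes $|k_1|,\dots,|k_r|$ {\em carrier modes}.

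\begin{prop}\label{arith}
There is $r=r(p)$ such that, for all large $N$ and all $|S_0|\leq N^{-3}$, some $k\in\Z^r\cap N\cK$ satisfies
\begin{equation}\label{a1}
\Big|\sum_j\nu(k_j)-S_0\Big|\leq N^{-2p-2}
\end{equation}
and
\begin{equation}\label{a2}
|\lambda_m+\lambda_n-\ell\cdot\omega|\geq N^{-4}
\end{equation}
whenever $|\ell|\leq30r$, $m+n=\ell\cdot k$, and neither $m$ nor $n$ is a carrier mode.
\end{prop}

Let $\bar w$ be the approximate solution of Section~\ref{nf} and $\bar u=\partial_x^{-1}\bar w$. A bar on $c,y_\pm,D_\pm,A$ means that they are computed from $\bar w$. The error $E=\bar u_{tt}-P(\bar u_x)_x+\mu\bar u$ satisfies $\|E\|_{C^2}\lesssim a^{M+1}$.

\begin{prop}\label{focus}
One can choose $k$ satisfying \eqref{a2}, and $a\sim N^{-p}$, with the following property. There are a number $\sigma\sim N^{-3}a^r$, a function $\phi$ with $|\phi_x|\sim N$, and weights $J_\pm=1+o(1)$ with $|\partial_xJ_\pm|\lesssim1$, such that
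\begin{align*}
\bar D_+\phi&=-\sigma\sin\phi+O(\sigma/N),\\
\bar D_+\log J_+&=-\bar A\bar y_++\sigma\cos\phi+O(\sigma/N),\\
\bar D_-\log J_-&=-\bar A\bar y_-+O(\sigma/N).
\end{align*}
\end{prop}

Put $n_0=\lceil\sigma^{-B}\rceil$ and $\delta=\sigma n_0^{-s}$, and choose $x_0$ with $\phi(0,x_0)\in2\pi\Z$. Our data are
\begin{equation}\label{data}
u_0=\bar u(0),\qquad u_1=\bar u_t(0)+\frac{\delta}{n_0}\sin n_0(x-x_0).
\end{equation}
Their norm in $H^{s+1}\times H^s$ is $O(N^{-2})$. Since $\sigma\geq a^{r+1}$, our choice of $M$ gives
\begin{equation}\label{res}
\|E\|_{C^2}\leq\sigma^{12}\delta n_0^{-2}.
\end{equation}
For $\tilde u=u-\bar u$ define
\begin{gather*}
X=\|\tilde u_x\|_{H^{-1/2}}+\|\tilde u_t\|_{H^{-1/2}},\qquad Y=\|\tilde u_{xx}\|_\infty+\|\tilde u_{xt}\|_\infty,\\
Z=\|\tilde u_x\|_\infty+\|\tilde u_t\|_\infty .
\end{gather*}
Then $X(0)\sim\delta n_0^{-3/2}$. Splitting into low and high frequencies gives $Z\lesssim\sqrt{XY}$.

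\begin{prop}\label{stab}
There is $C_*$, depending only on $P$ and $\mu$, with the following property. Suppose that $u$ is smooth on $[0,t_1]$, $t_1\leq\sigma^{-2}$, and that $X\leq\sigma^{40}$, $Y\leq1$, $Z\leq\sigma$ there. Then
\[
X(t)\lesssim X(0)\exp\Big(C_*\int_0^tY\Big),\qquad 0\leq t\leq t_1 .
\]
\end{prop}

We first deduce the theorem from these propositions. We use the standard local theory for hyperbolic systems \cite[Chapter 2]{majda}: a smooth solution continues, and depends continuously on its data, as long as $u_x$ stays small and $u_{xx},u_{xt}$ stay bounded.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $e(t)=\delta e^{2\sigma t}$, and define $T_1$ by $e(T_1)=\sigma$. Then $\sigma T_1\sim\log N$. Let $C_0$ be a large constant. Let $t_1$ be the supremum of the times $t\leq T_1+C_0/\sigma$ such that $u$ is smooth on $[0,t]$ and satisfies there
\begin{equation}\label{boot}
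\max_x y_+\leq\tfrac12,\qquad Z\leq\sigma^2e,\qquad X\leq\sigma^{40}.
\end{equation}
Note that $e\lesssim\sigma$ on this interval.

Put $\rho_\pm=J_\pm^2(y_\pm-\bar y_\pm)$. We have $D_\pm=\bar D_\pm+O(Z)\partial_x$, and $\bar y_\pm$ satisfy \eqref{ric} up to $O(\|E\|_{C^1})$. So \eqref{res} and Proposition~\ref{focus} give
\begin{align}
D_+\rho_+&=AJ_+^{-2}\rho_+^2+\big(2\sigma\cos\phi+O(\sigma/N)\big)\rho_++O(\sigma^2e),\label{rp}\\
D_-\rho_-&=AJ_-^{-2}\rho_-^2+O(\sigma/N)\rho_-+O(\sigma^2e),\label{rm}
\end{align}
with $AJ_\pm^{-2}=2A_0+o(1)$. Initially $\rho_\pm=(1+o(1))\delta\cos n_0(x-x_0)$. The $O(\sigma/N)$ terms are harmless, because $\sigma t_1/N\to0$. Integrating along characteristics, we obtain the following bounds.

First, \eqref{rm} gives $|\rho_-|\lesssim\delta+\sigma e$. The quadratic term in \eqref{rp} is nonnegative, so $\rho_+\geq-Ce$. For $t\leq T_1-C_0/\sigma$ we have $\int_0^te\leq e^{-2C_0}$, so for large $C_0$ a continuity argument gives $\rho_+\lesssim e$ at these times. Finally, \eqref{rp} implies $D_+\rho_+\geq A_0\rho_+^2$ wherever $\rho_+\geq C\sigma$. Since the solution exists up to $t_1$, this forces
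\[
\rho_+(t,x)\leq C\sigma+\frac1{A_0(t_1-t)} .
\]
Now $Y\leq(1+o(1))(\|\rho_+\|_\infty+\|\rho_-\|_\infty)+O(Z)$, and $\rho_+\leq\frac12+o(1)$. Together these bounds give, on $[0,t_1]$,
\begin{equation}\label{Y}
Y\leq1,\qquad Y\lesssim e/\sigma,\qquad \int_0^{t_1}Y\leq\frac2{A_0}\log\frac1\sigma+O(1).
\end{equation}
In particular $u$ is smooth at $t_1$. By Proposition~\ref{stab} and the choice of $B$, we have $X\lesssim\sigma^{50}\delta$. Hence $Z\lesssim\sqrt{XY}\lesssim\sigma^{24}e$. So the last two inequalities in \eqref{boot} are strict at $t_1$.

Now follow the $+$ characteristic that starts at $x_0$. Along it,
\[
D_+\phi=-\sigma\sin\phi+O(\sigma/N),
\]
so $\cos\phi=1+O(1/N)$. By \eqref{rp}, $\rho_+\geq e/2$ on this curve, and then $D_+\rho_+\geq A_0\rho_+^2$. If $t_1\geq T_1$, we have $\rho_+(T_1)\geq\sigma/2$, which forces $t_1\leq T_1+2/(A_0\sigma)$. For large $C_0$, the only remaining way for the interval to end is
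\[
\max_xy_+(t_1)=\tfrac12 .
\]

The Riemann invariants $R_\pm=u_t\mp\int_0^wc$ satisfy $D_\pm R_\pm=-\mu u$. Therefore
\[
D_\pm(R_\pm-\bar R_\pm)=O(Z+\|E\|_\infty).
\]
By Gronwall's inequality, $Z\lesssim\sigma^3$ for as long as the solution exists in $[t_1,t_1+4/A_0]$. On this interval \eqref{ric} gives $D_+y_+\geq A_0y_+^2$ wherever $y_+\geq\frac14$. Hence the lifespan satisfies $T\leq t_1+4/A_0$. Since $u_x$ stays small, the second derivatives are unbounded as $t\to T$.

We have $T\leq\sigma^{-2}\leq\eps^{-R}$ with $R=2pr+7$. The bound on $(u_x,u_t)$ and \eqref{nearlin} follow from $Z\lesssim\sigma^3$ and $Q=2a\sum\cos\theta_j+O(a^2)$. For nearby data, continuous dependence on $[0,t_1]$ gives $\max y_+(t_1)>\frac14$ and $Z(t_1)\lesssim\sigma^3$, so the previous paragraph applies to them too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{arith}]
We use a version of the Davenport--Heilbronn method. Let the $k_j$ be independent and uniformly distributed on the integers in the sides of $N\cK$. Put $p_1=2p+3$ and
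\[
\varphi_j(T,\eta)=\E\,e^{i(T\nu(k_j)+\eta k_j)} .
\]
We claim that for some $\theta_0>0$, depending only on $p$,
\begin{equation}\label{vdc}
|\varphi_j(T,\eta)|\lesssim(1+|T|/N+N|\eta|)^{-\theta_0},\qquad |T|\leq N^{p_1},\ |\eta|\leq\pi .
\end{equation}
We recall two estimates for the average of $e^{if(k)}$ over an interval of length $\sim N$. If $|f^{(d)}|\sim\lambda$ with $d\geq2$, the average is
\[
O\big(\lambda^{1/(2^d-2)}+N^{-2^{2-d}}\lambda^{-1/(2^d-2)}\big)
\]
by van der Corput's theorem \cite[Theorem 5.13]{titch}. If $f'$ is monotone and at distance at least $\lambda$ from $2\pi\Z$, it is $O(1/(N\lambda))$ \cite[Theorem 2.1]{gk}.

Here $|\nu^{(d)}|\sim N^{-d-1}$. For $|T|\leq N^{5/2}$, the first estimate with $d=2$ gives $(1+|T|/N)^{-1/6}$. If $N|\eta|$ is much larger than $1+|T|/N$, the second gives $(N|\eta|)^{-1}$. For $N^{d-1/2}\leq|T|\leq N^{d+1/2}$ with $d\geq3$, the first gives $N^{-2^{-d-1}}$. This proves \eqref{vdc}. Choose $r_0>2/\theta_0$ and $r=250r_0$.

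Let $\chi\geq0$ be a nonzero Schwartz function with $\widehat\chi$ supported in $[-1,1]$. Put $S=\sum\nu(k_j)$ and $\mathcal W=N^{p_1-1}\chi(N^{p_1}(S-S_0))$. Then
\[
\E\,\mathcal W=\frac1{2\pi}\int\widehat\chi(N^{1-p_1}T)\,e^{-iTNS_0}\prod_j\varphi_j(NT,0)\,dT .
\]
By \eqref{vdc} and dominated convergence, this tends to $\int\chi$ times the density at $0$ of $\frac\mu2\sum1/\kappa_j$, where $\kappa$ is uniform in $\cK$. The limit is positive, because the sum vanishes at the center of $\cK$. The points that violate \eqref{a1} contribute $o(1)$ to $\E\,\mathcal W$. It remains to show the same for the points that satisfy \eqref{a1} and violate \eqref{a2} for a given $\ell$.

At least half of the entries of $\ell$ satisfy $|\ell_j|\leq60$. So $\ell_j$ takes a single value $\ell_*$ on some set $I$ of $r_0$ indices. Let $\ell'=\ell-\ell_*\one$, which vanishes on $I$. Fix $(k_j)_{j\notin I}$ and an integer $K$, and average over the remaining variables. Fourier inversion and \eqref{vdc} give
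\begin{equation}\label{joint}
\E_I\big[\mathcal W\,1_{\{\one\cdot k=K\}}\big]\lesssim\frac1N\iint_{|T|\leq N^{p_1},\,|\eta|\leq\pi}\prod_{j\in I}|\varphi_j|\,dT\,d\eta\lesssim\frac1N .
\end{equation}

Suppose that \eqref{a1} holds and \eqref{a2} fails. Then $(\lambda_m-m)+(\lambda_n-n)=O(1/N)$, so $m$ and $n$ are positive and of size $N$. Since $S=O(N^{-3})$,
\[
m+n=\Sigma:=\ell'\cdot k+\ell_*K,\qquad \frac1m+\frac1n=\Xi+O(N^{-3}),\quad \Xi:=\sum\frac{\ell_j'}{k_j}.
\]
In particular $\Xi\sim1/N$, so $\ell'\neq0$. Moreover
\[
(m-n)^2=G^2+O(1),\qquad G^2:=\Sigma^2-4\Sigma/\Xi .
\]
The function $G$ is homogeneous of degree one in the variables $(k_j)_{j\notin I}$ and $K$, which range over a box of side $O(N)$.

Suppose first that $G^2$ is not the square of a linear form with rational coefficients. We may discard a part of the box of arbitrarily small relative volume, and assume $G\sim N$. Then $G$ is within $O(1/N)$ of an integer. On each connected piece, some partial derivative of $G$ is nonconstant or is an irrational constant. Fix a large $H$. Two such lattice points at distance at most $H$ in that direction force the derivative to be within $o(1)$ of a rational with denominator at most $H$. This happens only on a part of the box of relative volume $o(1)$. So the proportion of such points is at most $1/H+o(1)$. By \eqref{joint}, their contribution to $\E\,\mathcal W$ tends to zero.

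Now suppose that $G$ is a rational linear form. Then $\ell_*=0$, since otherwise $G^2$ is a quadratic polynomial in $K$ with distinct roots. The linear forms $m_\pm=(\Sigma\pm G)/2$ satisfy
\[
\frac1{m_+}+\frac1{m_-}=\sum\frac{\ell_j}{k_j},\qquad m_++m_-=\ell\cdot k .
\]
Comparing poles leaves two cases. In the first, $\ell$ has two nonzero entries, both $\pm1$, and $\{m_+,m_-\}=\{\ell_ik_i,\ell_jk_j\}$. Then $\{m,n\}=\{m_+,m_-\}$ consists of carrier modes, which is excluded. In the second, $\ell=\ell_je_j$ and $G^2=(\ell_j^2-4)k_j^2$, so $\ell_j=\pm2$. Then $m+n=2|k_j|$ with $m\neq n$, and convexity gives $\lambda_m+\lambda_n-2\lambda_{|k_j|}\gtrsim N^{-3}$. Thus \eqref{a2} cannot fail in either case.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{focus}]
Apply Proposition~\ref{arith} with $S_0=\frac\mu2\Theta(0,\kappa^0)N^{-2p-1}$. The detuning \eqref{det} then changes sign between $a=\frac12N^{-p}$ and $a=2N^{-p}$. Choose $a$ so that it vanishes. By \eqref{straight},
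\[
\bar D_+\phi=\sigma'\cos\phi+O(ha^{r+1}),\qquad \sigma'=\tfrac12\mu h\,a^r\gamma\,\one\cdot\kappa .
\]
The identity \eqref{Fid} holds for $\bar w$ up to $O(a^{M+1})$. Combining it with \eqref{kin}, we get
\[
\bar D_+\log\frac{F}{|\sqrt{\bar c}\,\phi_x|^3}=3\sigma'\sin\phi+h^3\cR+O(ha^{r+1}).
\]
Take the Fourier coefficient of both sides at the harmonic $\one$ in the variable $\vartheta$. The logarithm is a constant plus $O(a)$, and the detuning is zero. So by \eqref{straight} the left side contributes $O(ha^{r+1})$. Hence
\[
\frac3{2i}\,\sigma'=-h^3a^r\cR_*(h,\kappa)+O(ha^{r+1}).
\]
Since $a=o(h^2)$, we conclude that $\sigma=|\sigma'|\sim h^3a^r$. Shift $\phi$ by $\pm\pi/2$ and put $J_+=(\one\cdot k)/(\sqrt{\bar c}\,\phi_x)$. The first two formulas follow, using \eqref{kin}.

For the other family there is no resonance, because $h\bar D_-=-2\dk+O(h^2)$ and $\ell\cdot\kappa\neq0$. Order by order we find $\phi_-=x+h\beta_-(\theta)$, with $\beta_-=O(a)$, such that $\bar D_-\phi_-$ is constant up to $O(a^{r+1})$. Put $J_-=1/(\sqrt{\bar c}\,\partial_x\phi_-)$ and use \eqref{kin}. The error is $O(Na^{r+1})=O(\sigma/N)$.
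\end{proof}

\begin{proof}[Proof of Proposition~\ref{stab}]
The difference satisfies
\[
\tilde u_{tt}+\mathcal L\tilde u=f,\qquad \mathcal L=-\partial_x\bar c^{\,2}\partial_x+\mu,\qquad f=(g\,\tilde u_x^2)_x-E,
\]
where $g=\int_0^1(1-\eta)P''(\bar w+\eta\tilde u_x)\,d\eta$. Put
\[
z=\bar c^{\,1/2}\Lambda^{1/2}\tilde u+i\,\bar c^{\,-1/2}\Lambda^{-1/2}\tilde u_t .
\]
Then $\|z\|_2$ is equivalent to $X$, with constants depending only on $\mu$. Also $z_t=\cA z+i\bar c^{\,-1/2}\Lambda^{-1/2}f$, where $\cA z=\cA^+z+\cA^-\bar z$ and
\begin{gather*}
\cA^+=-\frac i2(H_1+H_2),\qquad \cA^-=\frac{\bar c_t}{2\bar c}+\frac i2(H_1-H_2),\\
H_1=\bar c^{\,1/2}\Lambda\bar c^{\,1/2},\qquad H_2=\bar c^{\,-1/2}\Lambda^{-1/2}\mathcal L\Lambda^{-1/2}\bar c^{\,-1/2}.
\end{gather*}
The operator $\cA$ is Hamiltonian: $\cA^+$ is skew-adjoint and $\cA^-$ equals its transpose. Both $H_1$ and $H_2$ equal $\bar c\Lambda$ modulo bounded operators, so $\cA^-$ is bounded. We write $\|\cA\|_*=\|\cA^+\Lambda^{-1}\|+\|\cA^-\|$, with operator norms on $L^2$.

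\smallskip\noindent{\em Normal form.}
Keeping $\Omega$ fixed, expand $\cA=-i\Lambda+\sum_{d=1}^{30r}a^d\cA_d+a^{30r+1}\cA_{\rm rem}$. The commutator estimates just used involve a fixed number of derivatives of $\bar c$, and each derivative costs a factor $N$. So there is an absolute constant $C_1\geq6$ such that all coefficients, and the remainder, have $\|\cdot\|_*\lesssim N^{C_1}$.

The matrix of $\cA_d$ in the Fourier basis has boundedly many nonzero diagonals. An entry from mode $n$ to mode $m$ has time dependence $e^{-i\ell\cdot\Omega t}$ with $|\ell|\leq d$. For $\cA_d^+$ we have $m-n=\ell\cdot k$, and the corresponding divisor is $\lambda_m-\lambda_n-\ell\cdot\Omega$. For $\cA_d^-$ we have $m+n=\ell\cdot k$, and the divisor is $\lambda_m+\lambda_n-\ell\cdot\Omega$. Recall that $\Omega=\omega+O(a^2)$. We remove two kinds of entries.

The first kind are the entries of $\cA_d^-$ between two noncarrier modes. Their divisors are $\gtrsim N^{-4}$ by \eqref{a2}, and $\gtrsim\lambda_m$ when $|m|\geq CN$.

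The second kind are all entries between a carrier mode and a noncarrier mode $m$. Here $m=\ell'\cdot k$ with $|\ell'|\leq d+1$, and the divisor is $\pm(\lambda_m-\ell'\cdot\omega)+O(a^2)$. If $\ell'\ne\pm e_j$, then $|\lambda_m^2-(\ell'\cdot\omega)^2|\gtrsim1$ by \eqref{gen}. If $\ell'=\pm e_j$, then $m=-|k_j|$ and $\lambda_m-\ell'\cdot\omega=2\lambda_m$. So these divisors are $\gtrsim1/N$.

Let $\cA_d'$ consist of these entries. Dividing by the divisors, we find a Hamiltonian operator $\mathcal G_d$ with
\[
\partial_t\mathcal G_d+[\mathcal G_d,-i\Lambda]=-\cA_d',\qquad \|\Lambda\mathcal G_d\|+\|\mathcal G_d\Lambda\|\lesssim N^{C_1}\|\cA_d\|_* .
\]
With $\mathcal G=a^d\mathcal G_d$, the substitution $z\mapsto e^{\mathcal G}z$ adds to $\cA$ the series
\[
\sum_{i\geq0}\frac{\operatorname{ad}_{\mathcal G}^i}{(i+1)!}\Big(-a^d\cA_d'+[\mathcal G,\cA+i\Lambda]\Big).
\]
Its terms are bounded operators with the same structure. We do this for $d=1,\dots,30r$. The bounds $\|\cA_{d'}\|_*\lesssim N^{(2d'-1)C_1}$ are preserved at each step, so the expansion parameter is $aN^{2C_1}\lesssim a^{1/2}$.

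Let $\zeta=\mathcal Uz$ be the final variable. The operator $\mathcal U$ is $I+o(1)$ on $H^i$ for $|i|\leq2$. Split $\zeta$ into its carrier part $\zeta^{c}$ and its noncarrier part $\zeta^{n}$. Since $a^{15r}\leq\sigma^{10}$,
\begin{equation}\label{split}
\zeta_t=(\mathcal B^{c}\oplus\mathcal B^{n})\zeta+O(\sigma^{10})\zeta+\tilde f,\qquad \tilde f=\mathcal U\big(i\bar c^{\,-1/2}\Lambda^{-1/2}f\big).
\end{equation}
The error operator is bounded on $L^2$. The block $\mathcal B^{c}$ is a Hamiltonian matrix on $\mathbb R^{2r}$. The block $\mathcal B^{n}$ is complex linear and skew-adjoint; it includes the noncarrier block of the unbounded remainder.

\smallskip\noindent{\em The carrier block.}
Differentiate the family $\bar u$ with respect to the amplitudes $\alpha_j$ and to shifts of the phases $\theta_j$, and normalize. This gives $2r$ solutions of the linearized equation, of size $O(1+t)$, up to errors $O(\sigma^{10}(1+t))$. Their carrier parts form a matrix $\Psi(t)$. The matrix $\Psi(0)$ is orthogonal up to $o(1)$, and for $t\leq\sigma^{-2}$,
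\[
\|\Psi\|\lesssim\sigma^{-2},\qquad \Psi'=\mathcal B^{c}\Psi+O(\sigma^8).
\]
The propagator $\Phi(t)$ of $\mathcal B^{c}$ is symplectic, so $\|\Phi^{-1}\|=\|\Phi\|$. Duhamel's formula gives $\sup\|\Phi\|\lesssim\sigma^{-2}+\sigma^6\sup\|\Phi\|^2$. By continuity, $\|\Phi\|\lesssim\sigma^{-2}$. Therefore
\begin{equation}\label{car}
\|\Phi(t)\Phi(t')^{-1}\|\lesssim\sigma^{-4},\qquad 0\leq t,t'\leq\sigma^{-2}.
\end{equation}

\smallskip\noindent{\em The nonlinear term.}
For a function $v$ of mean zero,
\begin{equation}\label{prod}
\|v^2\|_{H^{1/2}}\leq C\|v_x\|_\infty\|v\|_{H^{-1/2}} .
\end{equation}
Indeed, for the Littlewood--Paley pieces of $v$ we have
\[
\lambda^{1/2}\|v_\lambda\,v_{\leq\lambda}\|_2\leq C\|v_x\|_\infty\,\lambda^{-1/2}\|v_{\leq\lambda}\|_2 .
\]
The right side is square summable over dyadic $\lambda$, and each product has frequencies $O(\lambda)$. This proves \eqref{prod}. Since $Y\leq1$, the Lipschitz norm of $g$ is bounded in terms of $P$. Hence
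\[
\|\tilde f\|_2\leq C(XY+\|E\|_2),
\]
with $C$ depending only on $P$ and $\mu$. The carrier part is much smaller. By interpolation $\|\tilde u_x\|_2^2\lesssim X^{4/3}$, so
\[
\|\tilde f^{c}\|\lesssim N^2\|\tilde f\|_{H^{-2}}\lesssim N^2\big(X^{4/3}+\|E\|_2\big)\lesssim\sigma^{10}\big(X+X(0)\big).
\]
Similarly $\|\zeta^{c}(0)\|\lesssim N^2n_0^{-2}X(0)\leq\sigma^{10}X(0)$.

Let $\mathfrak m(t)=\sup_{[0,t]}\|\zeta\|_2$. By \eqref{split} and \eqref{car}, $\|\zeta^{c}(t)\|\lesssim\sigma^4\mathfrak m(t)$. Since $\mathcal B^{n}$ is skew-adjoint,
\[
\|\zeta^{n}(t)\|_2\leq\mathfrak m(0)+C\int_0^tY\mathfrak m+O(\sigma^8)\,\mathfrak m(t),
\]
where $C$ again depends only on $P$ and $\mu$. Adding the two bounds and applying Gronwall's inequality completes the proof.
\end{proof}

\section{Breaking of small waves in shallow water and in plasma: reduction and physical interpretation}\label{phys}

In a rotating layer of water with depth $\varrho$ and velocity $(U,V)$, depending on one horizontal variable, the shallow water equations are
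\begin{equation}\label{rsw}
\varrho_t+(\varrho U)_x=0,\qquad U_t+UU_x+g\varrho_x=fV,\qquad V_t+UV_x=-fU .
\end{equation}
Here $g>0$ is gravity and $f\neq0$ is the Coriolis parameter. The rest state is $\varrho=H$, $U=V=0$. For electrons of density $\varrho$ in a uniform background of ions, with adiabatic exponent $\gamma\geq1$, the Euler--Poisson system is
\begin{equation}\label{ep}
\varrho_t+(\varrho U)_x=0,\qquad U_t+UU_x+\varrho^{\gamma-2}\varrho_x=-\mathcal E,\qquad \mathcal E_x=1-\varrho .
\end{equation}
The field $\mathcal E$ has mean zero, and the rest state is $\varrho=1$, $U=0$.

\begin{theo}\label{cor}
Consider \eqref{rsw} or \eqref{ep}, with any values of the parameters and any spatial period $L$. For every $s\geq3$ and every sufficiently small $\eps>0$ there are smooth periodic data within $\eps$ of the rest state in $H^s$ with the following property. The solution stays within $\eps$ of the rest state in $L^\infty$, and $(\varrho_x,U_x)$ blows up at a time $T\leq C\eps^{-R(s)}$. The data have the same mass as the rest state and, for \eqref{rsw}, the same potential vorticity.
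\end{theo}

\begin{proof}
Label the particles by $\alpha$ and write their positions as $x=\alpha+u(t,\alpha)$, where $u$ is periodic with mean zero. For \eqref{rsw} put
\[
\varrho=\frac H{1+u_\alpha},\qquad U=u_t,\qquad V=-fu .
\]
The first and third equations hold identically, and $(f+V_x)/\varrho=f/H$. The second becomes
\[
u_{tt}-gH(1+u_\alpha)^{-3}u_{\alpha\alpha}+f^2u=0 .
\]
For \eqref{ep} put $\varrho=1/(1+u_\alpha)$, $U=u_t$ and $\mathcal E=u$. We obtain
\[
u_{tt}-(1+u_\alpha)^{-\gamma-1}u_{\alpha\alpha}+u=0 .
\]
After rescaling, both are \eqref{kg} with $1/P'(w)=(1+w)^{\gamma+1}$. For \eqref{rsw} we have $\gamma=2$ and $\mu=f^2L^2/(4\pi^2gH)$. For \eqref{ep} we have $\mu=L^2/(4\pi^2)$. Condition \eqref{hyp} holds, since $\gamma(\gamma+1)\neq0$.

Take the solution from Theorem~\ref{main}, with $\eps$ replaced by a small multiple of it. The map $\alpha\mapsto x$ is close to the identity in $H^{s+1}$ at $t=0$, and in $C^1$ up to the blow-up time. So the smallness of the data, the amplitude bound and the blow-up all carry over to the Eulerian variables.
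\end{proof}

Solutions that depend on one variable also solve the corresponding systems on rectangular tori of higher dimension, so small data global regularity fails there as well.

The waves in Theorem~\ref{cor} are short compared with the deformation radius $\sqrt{gH}/|f|$, or with the Debye length. Their amplitude gives no warning of the singularity, which is caused by a slow convergence of characteristics toward a periodic array of moving points. On the line a localized group of such waves disperses before this convergence has any effect. On the circle the same waves keep meeting, and the effect accumulates. The exponent $R(s)$ given by our proof is very large, and we have not tried to optimize it.

\begin{thebibliography}{99}

\bibitem{bit} A.~Babin, A.~Ilyin, E.~Titi, {\em On the regularization mechanism for the periodic Korteweg--de Vries equation}, Comm. Pure Appl. Math. 64 (2011).

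\bibitem{bmn} A.~Babin, A.~Mahalov, B.~Nicolaenko, {\em Global regularity of 3D rotating Navier--Stokes equations for resonant domains}, Indiana Univ. Math. J. 48 (1999).

\bibitem{chen} X.~Chen, {\em Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{cqx} B.~Cheng, P.~Qu, C.~Xie, {\em Singularity formation and global existence of classical solutions for one-dimensional rotating shallow water system}, SIAM J. Math. Anal. 50 (2018).

\bibitem{ckstt} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, {\em Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).

\bibitem{del1} J.-M.~Delort, {\em A quasi-linear Birkhoff normal forms method. Application to the quasi-linear Klein--Gordon equation on $\mathbb S^1$}, Ast\'erisque 341 (2012).

\bibitem{del2} J.-M.~Delort, {\em Quasi-linear perturbations of Hamiltonian Klein--Gordon equations on spheres}, Mem. Amer. Math. Soc. 234 (2015).

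\bibitem{etz} M.~B.~Erdo\u{g}an, N.~Tzirakis, V.~Zharnitsky, {\em Nearly linear dynamics of nonlinear dispersive waves}, arXiv:1009.5930.

\bibitem{gk} S.~W.~Graham, G.~Kolesnik, {\em Van der Corput's Method of Exponential Sums}, Cambridge University Press, 1991.

\bibitem{ghj} R.~Grimshaw, K.~Helfrich, E.~R.~Johnson, {\em The reduced Ostrovsky equation: integrability and breaking}, Stud. Appl. Math. 129 (2012).

\bibitem{ghz} Y.~Guo, L.~Han, J.~Zhang, {\em Absence of shocks for one dimensional Euler--Poisson system}, Arch. Ration. Mech. Anal. 223 (2017).

\bibitem{lmmt} B.~Langella, A.~Maspero, F.~Murgante, S.~Terracina, {\em Transfer of energy for pure-gravity water waves with constant vorticity}, arXiv:2604.08343.

\bibitem{lax} P.~D.~Lax, {\em Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys. 5 (1964).

\bibitem{majda} A.~Majda, {\em Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.

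\bibitem{mm} A.~Maspero, F.~Murgante, {\em One dimensional energy cascades in a fractional quasilinear NLS}, arXiv:2408.01097.

\bibitem{titch} E.~C.~Titchmarsh, {\em The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.

\end{thebibliography}

\end{document}
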